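\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Defn}[equation]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\IH}{\operatorname{Im}\mathbb{H}}
\newcommand{\G}{\mathrm{G}_2}
\newcommand{\SLC}{\operatorname{SL}(3;\mathbb{C})}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\w}{\wedge}
\newcommand{\del}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\cC}{\mathcal{C}}

\title{An $h$-principle for closed $\G$ 3-forms after a single stabilisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $W$ be the $S^3$-bundle over $S^4$ which has a section and has $p_1=4$. We prove an existence $h$-principle for closed $\G$ 3-forms on every closed 7-manifold with $W$ as a connected summand, whatever its fundamental group. Each homotopy class of $\G$ 3-forms contains a closed form, in any prescribed cohomology class which is positive on the fibre of $W$, and with arbitrarily large Hitchin volume. On torsion-free 2-connected manifolds with $b_3\geq2$ and $p_1/4$ primitive, this covers every non-zero cohomology class. The underlying relative result is that every closed $\SLC$ 3-form on $S^6$ bounds a closed $\G$ 3-form on one fixed manifold, the complement of a ball in $W$. The exact case, and in particular $S^7$, is not settled.
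\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be an oriented 7-manifold. A $\G$ 3-form on $M$ is a 3-form which lies at each point in the $\operatorname{GL}_+(7;\R)$-orbit of the form $\phi_0$ of \S\ref{alg}. Such forms exist if and only if $M$ is spin. Two of them are \emph{homotopic} if they are joined by a path of $\G$ 3-forms, not necessarily closed. A $\G$ 3-form $\phi$ determines a metric, and so, when $M$ is closed, a volume $\mathcal H(\phi)$. The restriction of $\mathcal H$ to the closed $\G$ 3-forms in a cohomology class is the Hitchin functional. Its critical points are the torsion-free $\G$-structures \cite{Hi}.

Mayther \cite{Ma} proved the relative $h$-principle for several classes of closed stable forms, among them split $\G$ 3-forms, and deduced that their Hitchin functionals are unbounded above. His criterion also recovers the $h$-principles for closed $\G$ 4-forms \cite{CN1} and closed $\SLC$ 3-forms \cite{D1}. It does not apply to $\G$ 3-forms: for fixed $\rho$, the 2-forms $\omega$ for which $\dd t\w\omega+\rho$ is a $\G$ 3-form lie in a proper convex cone, so the relation is not ample. The closed manifolds known in the literature to carry closed $\G$ 3-forms come from special constructions, such as nilmanifolds \cite{Fe}, resolutions of orbifolds \cite{J,FFKM,MM} and twisted connected sums \cite{CHNP}. The general existence problem is recorded as open in \cite{FF}.

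Let $W$ be the unit sphere bundle of $\Lambda^2_+T^*S^4\oplus\R$. Let $S\cong S^3$ be a fibre, $K\cong S^4$ the section given by the summand $\R$, and $P$ a regular neighbourhood of $S\cup K$. Thus $P$ is the complement of a ball in $W$, and a 7-manifold contains a copy of $P$ exactly when it has $W$ as a connected summand. Orient $K$ so that $p_1[K]=4$. Given an orientation of $P$, orient $S$ so that $S\cdot K=1$.

\begin{Thm}\label{main}
Let $M$ be a closed, connected, oriented 7-manifold containing a copy of $P$. Let $\alpha\in H^3(M;\R)$ satisfy $\alpha[S]>0$. Then every $\G$ 3-form on $M$ is homotopic to a closed $\G$ 3-form $\phi$ with $[\phi]=\alpha$. Moreover $\mathcal H(\phi)$ can be made arbitrarily large.
\end{Thm}

\begin{Cor}\label{cor}
(1) For every closed, connected spin 7-manifold $M'$, each homotopy class of $\G$ 3-forms on $M'\#W$ contains a closed form.

(2) Let $M$ be a closed, oriented, 2-connected 7-manifold. Suppose that $H^4(M;\mathbb Z)$ is torsion-free of rank at least $2$ and that $p_1(M)/4$ is primitive. Then every non-zero class in $H^3(M;\R)$ contains closed $\G$ 3-forms in every homotopy class, and the Hitchin functional is unbounded above on every non-zero class.
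\end{Cor}

So on the manifolds in (2) there is no analogue of the K\"ahler cone for closed $\G$ 3-forms. Whether $\mathcal H$ is bounded on a cohomology class is discussed in \cite{Br}, and particular unbounded examples are given in \cite{Ma2}.

Theorem \ref{main} follows from a relative statement, which concerns the filling problem posed by Donaldson in \cite[\S3]{D1}.

\begin{Thm}\label{fill}
Let $\Phi$ be a $\G$ 3-form on $P$ whose restriction $\rho$ to $\del P\cong S^6$ is closed. For every sufficiently small $v>0$ there is a closed $\G$ 3-form $\phi$ on $P$ with $\phi|_{\del P}=\rho$ and $\int_S\phi=v$, which is homotopic to $\Phi$ through $\G$ 3-forms restricting to $\rho$.
\end{Thm}

Every $\SLC$ 3-form on $\del P$ extends to a $\G$ 3-form on $P$, since the space of $\G$ 3-forms on $\R^7$ is homotopy equivalent to $\R P^7$ and $H^2(P,\del P;\mathbb Z/2)=0$. So every closed $\SLC$ 3-form on $S^6$ is filled by the same manifold $P$.

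These results fall short of the full $h$-principle. We do not know whether the summand $W$ can be removed. The forms constructed here are never exact, so nothing is proved about $S^7$, and no parametric statement is claimed.

The proof of Theorem \ref{fill} has three parts. In \S\ref{inv} we construct a closed 3-form on the cone over $S^6$ which is degenerate on a region fibred by 3-manifolds. Some of these fibres are discs, while others run into the region where the form is a $\G$ 3-form. A small perturbation of this cone is resolved by $P$. In \S\ref{def} we join the cone to $\rho$ by a closed form which fails to be a $\G$ 3-form only in finitely many standard defects. In \S\S\ref{thr}--\ref{abs} each defect is spread along a long, thin tube and carried into the fibres of the second kind, which absorb it.

The plan of reducing to standard holes and absorbing them in one special region comes from Borman, Eliashberg and Murphy \cite{BEM}. Conical singularities are used in a similar way in the symplectic $h$-principle of Eliashberg and Murphy \cite{EMu}. The degenerate forms of \S\ref{tow} are variants of the spacelike sections of Baraglia \cite{Ba} and Donaldson \cite{D2}. The two pieces of $P$ are the manifolds underlying two of the Bryant--Salamon examples \cite{BS}, and the inversion in \S\ref{inv} is a version of the classical Kelvin transform.

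\section{Preliminaries}

\subsection{Definite and degenerate 3-forms}\label{alg}

Write points of $\R^7=\IH\oplus\HH$ as $(x,y)$. For $x\in\IH$ let $x\cdot\omega$ be the 2-form $(U,V)\mapsto\langle Ux,V\rangle$ on $\HH$, and write $\omega_1,\omega_2,\omega_3$ for the forms given by $x=i,j,k$. Orient $\HH$ by $\omega_1^2$, and put
\[
\phi_\del=\dd(x\cdot\omega)=\sum\dd x^i\w\omega_i,\qquad \phi_0=\dd x^{123}+\phi_\del .
\]
Let $\sigma$ be the area form of $S^2$, pulled back by $n=x/|x|$, so that $\dd(|x|^3\sigma)=3\,\dd x^{123}$.

Call a 3-form \emph{definite} if it lies in the $\operatorname{GL}(7;\R)$-orbit of $\phi_0$, \emph{degenerate} if it lies in the orbit of $\phi_\del$, and \emph{admissible} if it is one or the other. On a connected manifold, a definite form is a $\G$ 3-form for exactly one orientation. It will therefore be enough to check definiteness.

\begin{Lem}\label{lin}
(1) For $\alpha\in\HH^*$, the form $\phi_\del+\alpha\w\dd x^{23}+c\,\dd x^{123}$ is definite if and only if $c>|\alpha|^2/4$.

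(2) A degenerate form $\phi$ determines an oriented 3-plane $H$, equal to $\IH$ for $\phi_\del$. Near $\phi$ there is a smooth function $\Delta$ such that the definite forms are $\{\Delta>0\}$, the degenerate forms are $\{\Delta=0\}$, and $\dd\Delta_\phi(\gamma)$ is a positive multiple of $\gamma|_H$.
\end{Lem}

\begin{proof}
Suppose first that $\alpha=0$. If $c>0$, rescale. The quadratic form $(\iota_v\phi)^2\w\phi$ is proportional to $c$ on $\IH$ and independent of $c$ on $\HH$, so it is not definite for $c\le0$. Next, the substitution $y\mapsto y+t(-x^1i+x^2j+x^3k)$ takes $\phi_\del$ to $\phi_\del-2t\,\dd y^1\w\dd x^{23}+t^2\dd x^{123}$. Left multiplication by unit quaternions fixes $\phi_\del$ and rotates $\dd y^1$ arbitrarily. This proves (1).

The tangent space to the orbit at $\phi_\del$ is $\{\gamma:\gamma|_{\IH}=0\}$. Indeed, terms with two factors $\dd x$ come from substitutions like the one above, terms with one from $\mathfrak{gl}(3)\oplus\mathfrak{gl}(4)$, and terms with none from $x\mapsto x+Ly$. So $(g,c)\mapsto g^*(\phi_\del+c\,\dd x^{123})$ is a submersion at $(1,0)$. Take $\Delta=c$ on a local slice.
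\end{proof}

\begin{Cor}\label{pert}
Let $\phi$ be admissible on a compact set, and let $\gamma|_H>0$ wherever $\phi$ is degenerate. Then $\phi+\lambda\gamma$ is definite there for all small $\lambda>0$.\qed
\end{Cor}

Some forms below will be admissible except in regions with coordinates $(x,y)$, where they become definite on adding a large multiple of $\dd x^{123}$. Adding such a term and then applying Corollary \ref{pert} gives a definite form, not necessarily closed. Its homotopy class does not depend on the choices, and we call it the \emph{formal class} of the original form.

\subsection{Towers}\label{tow}

Let $X$ be an oriented 4-manifold and $\vartheta$ the tautological 2-form on $\Lambda^2T^*X$. For a metric $g$ with oriented orthonormal coframe $e:TX\to\HH$, let $Z(g)\subset\Lambda^2T^*X$ be the sphere bundle of forms $e^*(n\cdot\omega)$, $n\in S^2$.

\begin{Defn}
A \emph{tower} over $X$ is a family of metrics $g_\tau$ with $\dot g=\del_\tau g>0$, together with the form $\dd\vartheta$ on the 7-manifold $\bigsqcup_\tau Z(g_\tau)$. The range of $\tau$ may vary over $X$. A \emph{level} is a section $\tau=\tau(y)$, identified with the metric it defines.
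\end{Defn}

For example, $g_\tau=\tau|\dd y|^2$ gives $\phi_\del$, with $x=\tau n$. If $g^-<g^+$, the towers from $g^-$ to $g^+$ with prescribed germs at both ends form a non-empty convex set. They can therefore be patched using partitions of unity on $X$.

\begin{Lem}\label{tower}
(1) On any tower, $\dd\vartheta$ is degenerate and $H$ is tangent to the fibres over $X$.

(2) Let $X\subset\HH$ and $g_\tau=A(\tau)^2(\dd y^0)^2+B(\tau)^2|\dd\operatorname{Im}y|^2$, with the obvious coframes, and suppose $0<\dot g\le\Lambda g$. For a function $f(\tau,y)$, the form $\dd(\vartheta+f\sigma)$ is definite wherever
\[
f_\tau>\tfrac14\Lambda\,|\dd_yf|^2_{g_\tau}.
\]
\end{Lem}

We call a tower as in (2) \emph{flat}, and $f$ its \emph{flux}.

\begin{proof}
(1) Work at a point where $n=i$ and the coframe $e_\tau$ is the identity, and write $\dd n=\dd u^2j+\dd u^3k$. Then
\[
\dd\vartheta=\dd\tau\w\Omega+\dd u^2\w\omega_2+\dd u^3\w\omega_3+(\text{a 3-form on }X),\qquad\Omega=\del_\tau(e_\tau^*\omega_1).
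\]
The last term is removed by adding 1-forms on $X$ to $\dd\tau,\dd u^2,\dd u^3$. The antisymmetric part of $\dot e$ contributes a combination of $\omega_2,\omega_3$ to $\Omega$, which is removed by adding multiples of $\dd\tau$ to $\dd u^2,\dd u^3$. What remains of $\Omega$ is a $(1,1)$-form for the complex structure $U\mapsto Ui$, with $2\Omega(U,Ui)=\dot g(U,U)+\dot g(Ui,Ui)>0$. An element of $\operatorname{SL}(2;\mathbb C)$ fixes $\omega_2,\omega_3$ and takes $\Omega$ to a positive multiple of $\omega_1$.

(2) Neither of the two corrections is now needed. The eigenvalues of $\Omega$ satisfy $0<\Omega_1\le\Omega_2\le\Lambda$. Normalise $\Omega$ to $\kappa\omega_1$, where $\kappa^2=\Omega_1\Omega_2$, and put $x^1=\kappa\tau$. Lemma \ref{lin}(1) applies with $c=f_\tau/\kappa$ and $|\alpha|^2\le\kappa|\dd_yf|^2/\Omega_1$.
\end{proof}

\subsection{Hypersurfaces and known $h$-principles}

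An $\SLC$ 3-form $\rho$ on an oriented 6-manifold $N$ determines an almost complex structure $J$. The form $\dd t\w\omega+\rho$ is a $\G$ 3-form exactly when $\rho$ is an $\SLC$ 3-form and $\omega$ tames $J$ \cite[\S2.1]{D1}. For fixed $\rho$ this is a convex condition on $\omega$. We use three known facts.

\begin{enumerate}
\item[(G)] Suppose two closed $\G$ 3-forms, on the two sides of a compact hypersurface, have the same restriction to it. Then they can be joined smoothly by a change in an arbitrarily small neighbourhood \cite[Prop.~2]{D1}. (In a collar, write them as $\rho+\dd\int_0^t\omega$ and mollify the integral in $t$.)
\item[(H1)] On a connected, non-compact 7-manifold, every $\G$ 3-form is homotopic to an exact one (Gromov; see \cite[Thm.~10.2.1]{EMi}).
\item[(H2)] A path of $\SLC$ 3-forms with exact endpoints is homotopic, relative to its endpoints, to a path of exact $\SLC$ 3-forms (\cite[\S4]{D1}, \cite[\S7.2]{Ma}).
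\end{enumerate}

\section{Closed manifolds and Hitchin functionals via fillings}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{fill}]
Apply (H1) to the complement of a slightly smaller copy of $P$. After a homotopy, the given form $\Phi$ is then exact on a neighbourhood of $M_0=M\setminus\operatorname{int}P$. Since $\del P$ is a sphere, $H^3(M)=H^3(M_0)\oplus H^3(P)$, and $\alpha|_{M_0}$ is represented by a closed form $\alpha_0$ supported in the interior of $M_0$.

For small $\ep>0$, the form $\Phi+\ep\alpha_0$ is a closed $\G$ 3-form on $M_0$. By Theorem \ref{fill} and (G), it extends over $P$ with period $\ep\alpha[S]$. The result $\phi_\ep$ is homotopic to $\Phi$ and has class $\ep\alpha$. Its volume is bounded below independently of $\ep$, because of the contribution of $M_0$. So $\phi_\ep/\ep$ has class $\alpha$ and volume at least a constant times $\ep^{-7/3}$.
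\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (1) is immediate. For (2), let $\alpha\neq0$. As the rank is at least $2$, there is $K_1\in H_4(M)$ with $p_1[K_1]=4$ whose Poincar\'e dual is not proportional to $\alpha$. Then $\alpha$ is non-constant on $\{S_1\in H_3(M):S_1\cdot K_1=1\}$, so we can choose $S_1$ in this set with $\alpha[S_1]>0$. Complete $K_1$ to a basis of $H_4(M)$ using classes orthogonal to $S_1$.

Closed 2-connected 7-manifolds with torsion-free $H^4$ are classified up to connected sum with a homotopy sphere by $(H^4,p_1)$, and every isomorphism of these data is realised \cite{Wi,CN2}. So, up to a homotopy sphere, $M$ is a connected sum of $S^3$-bundles over $S^4$ whose sections represent the chosen basis. The first summand is $W$, and its fibre represents $S_1$. Now apply Theorem \ref{main}.
\end{proof}

\section{An invariant cone and its resolution}\label{inv}

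\subsection{Invariant 3-forms}

For $(q,n)\in S^3\times S^2\subset\HH\times\IH$, put
\[
e=q^{-1}\dd q,\qquad \eta=\langle n,e\rangle,\qquad \xi(U,V)=\langle e(U)n,e(V)\rangle .
\]
At $n=i$, write $e=\eta i+e_2j+e_3k$ and $\dd n=f_2j+f_3k$. Then
\begin{equation}\label{str}
\xi=-e_2\w e_3,\quad\sigma=f_2\w f_3,\quad\dd\eta=f_2\w e_2+f_3\w e_3+2\xi,\quad\dd\xi=\eta\w\zeta,
\end{equation}
where $\zeta=f_3\w e_2-f_2\w e_3$. Let $\mu$ be a 1-form and $a,b$ functions on a surface $\Sigma$, with $w=a+b>0$. On $\Sigma\times S^3\times S^2$ define
\[
\phi[\mu,a,b]=\dd\big((\tfrac12\mu+\dd a)\w\eta+w\,\xi+a\,\sigma\big).
\]

Consider the maps $\kappa(q,n)=(qn,-n)$ and $\iota(q,n)=(q^{-1},qnq^{-1})$. From \eqref{str},
\[
\kappa^*(\eta,\xi,\sigma)=(-\eta,\ \xi+\sigma-\dd\eta,\ -\sigma),\qquad\iota^*(\eta,\xi,\sigma)=(-\eta,\ \xi,\ \sigma-2\dd\eta).
\]
Hence $\kappa^*\phi[\mu,a,b]=\phi[-\mu,b,a]$ and $\iota^*\phi[\mu,a,b]=\phi[-\mu,a,b]$.

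If $x=sn$ and $y=rq$, then $x\cdot\omega=sr\,\dd r\w\eta+r^2s\,\xi$. For a function $f(r,s)$, put $\mu_f=2sr\,\dd r-2\dd f$ and $f^*=r^2s-f$. The flat form $\dd(x\cdot\omega+f\sigma)$, pulled back by the identity, $\kappa$, $\iota\circ\kappa$ and $\iota$ respectively, is then
\[
\text{I: }\phi[\mu_f,f,f^*],\qquad\text{II: }\phi[-\mu_f,f^*,f],\qquad\text{III: }\phi[\mu_f,f^*,f],\qquad\text{IV: }\phi[-\mu_f,f,f^*].
\]
We refer to these as charts of types I--IV.

\begin{Lem}\label{crit}
The form $\phi[\mu,a,b]$ is definite if and only if there are local coordinates $(l,w)$ on $\Sigma$ in which $\mu=F\,\dd l$, with
\begin{equation}\label{ineq}
F>0,\qquad F_w>0,\qquad a_l^2<a_w(1-a_w)F^2 .
\end{equation}
\end{Lem}

\begin{proof}
With $\nu=\mu+2\dd a$, the form is $\eta\w(\frac12\dd\mu+w\zeta)-\frac12\nu\w\dd\eta+\dd w\w\xi+\dd a\w\sigma$. This has the shape $c\,\theta^{123}+\sum\theta^i\w\Omega_i$. Here the $\theta^i$ span $\R\eta\oplus T^*\Sigma$, the $\Omega_i$ involve only $e_2,e_3,f_2,f_3$, and $c$ is proportional to $\dd\mu$. As in Lemma \ref{lin}, such a form is definite if and only if the $\Omega_i$ span a definite subspace for the wedge product and $c$ has one particular sign.

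By \eqref{str}, $\zeta$ is orthogonal to $\dd\eta$, $\xi$ and $\sigma$. For $U\in T\Sigma$, the square of $-\frac12\nu(U)\dd\eta+\dd w(U)\xi+\dd a(U)\sigma$ is $\frac14\zeta^2$ times the value on $U$ of the quadratic form $\mu^2+4\,\dd a\,\dd b$. So the first condition is that this quadratic form be positive definite. This forces $\dd w\w\mu\ne0$. In coordinates $(l,w)$ with $\mu=F\dd l$, it is the last inequality of \eqref{ineq}.

The triples $(\mu,\dd a,\dd b)$ satisfying the first condition have two components, distinguished by the sign of $\dd w\w\mu$. So the second condition prescribes the sign of $\dd\mu/(\dd w\w\mu)=F_w/F$. The type I chart with $f=s^3$ shows that this sign is positive.
\end{proof}

\subsection{The cone}\label{cone}

Take $\Sigma=\{(\theta,w):\theta\in\R,\ w>0\}$ and choose two functions.
\begin{itemize}
\item A function $p(\theta)$ equal to $1$ for $\theta\le0$ and to $-2$ for $\theta\ge7$, with $-0.45\le p'<0$ in between. Let $\theta_0$ be its zero.
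\item A function $\beta(r)$, constant near $0$, positive for $r<1$ and zero for $r\geq1$, with $-2r\le\beta'\le0$.
\end{itemize}
Put $r=e^{(8-\theta)/2}$ and
\[
a=-w\beta(r)/r^2,\qquad b=w-a,\qquad\mu=w\,(p\,\dd\log w-\dd\theta)+2\dd a,\qquad\phi_c=\phi[\mu,a,b].
\]
For $\theta\le0$ this is a type I chart with $s=e^\theta$ and $f=0$. For $\theta\ge7$ it is a type III chart with the above $r$ and with $f=s(r^2+\beta(r))$. We adjoin the locus $\{x=0,\,y\ne0\}$ of the first chart, called the \emph{edge}, and the locus $\{y=0,\,x\neq0\}$ of the second. The result is a smooth cone $\cC\cong(0,\infty)\times N$ over a closed 6-manifold $N$. Dilation of $w$ multiplies $\phi_c$ by the same factor.

By Lemma \ref{tower}(2), $\phi_c$ is definite for $\theta>8$. For $\theta\le8$ we have $a=0$. Write $\mu=F\dd l$ there, with $l$ constant on the curves $\dd\theta/\dd\log w=p(\theta)$. Then $\phi_c$ is the tower of metrics
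\[
\frac{F^2}{4w}\,\dd l^2+w\,g_{S^3},\qquad\text{where}\qquad\frac{\del\log F}{\del\log w}=1+p'\ge0.55 .
\]
These metrics increase to infinity with $w$. So $\phi_c$ is admissible, and it is degenerate exactly on $D=\{\theta\le8\}$, which includes the edge.

The fibres of this tower behave in two ways as $w$ decreases. Those with $\theta<\theta_0$ close up on the edge as discs. Those with $\theta>\theta_0$ enter the definite region, and we call them \emph{open}. For $\theta\geq7$, the open fibres are the sets $\{y=\text{const}\}$ of a type IV chart, whose coordinates $(r,s)$ equal the $(rs,1/s)$ of the type III chart. In this chart the flux is $a=-\beta(rs)/s$. The condition on $\beta'$ gives
\begin{equation}\label{margin}
a_s\ge\frac{|\dd_ya|^2}{2s^2},\qquad\text{strictly where }\theta>8 .
\end{equation}
The right-hand side is twice what Lemma \ref{tower}(2) requires.

Choose a radial coordinate $t=wT(\theta)$ on $\cC$. We take $T=e^{-\theta}$ for $\theta\le-1$, $-1\le(\log T)'\le0$ for $\theta\le0$, $T$ constant on $[0,9]$, and $T=e^{\theta-8}$ for $\theta\ge10$. Then $t=|y|^2$ near the edge, and $t$ is non-decreasing in $w$ along the fibres in $D$.

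Choose $h(\theta)\geq0$ equal to $e^{2\theta}$ for $\theta\le-1$, non-decreasing for $\theta\leq0$, constant on $[0,9]$, and zero for $\theta\geq10$. Put $\Theta=wh\,\sigma$. Near the edge $\Theta=|y|^2|x|^3\sigma$, so $\Theta$ is smooth. On $D$ we have $\dd\Theta|_H>0$ and $(\dd t\w\Theta)|_H\ge0$, and the second inequality is strict at $\theta=8$.

\begin{Lem}\label{onset}
Let $\chi(t)$ be non-decreasing, zero for $t\le1$, positive for $t>1$, and equal to $1$ for $t\geq2$. For all small $\lambda>0$, the form $\phi_\lambda=\phi_c+\lambda\,\dd\Theta$ is definite, and $\phi_c+\lambda\,\dd(\chi\Theta)$ is definite for $t>1$.
\end{Lem}

\begin{proof}
The first claim follows from Corollary \ref{pert} and homogeneity. For the second, let $\gamma=\dd(\chi\Theta)$. Near $D\cap\{1\le t\le2\}$ we have $\dd\Delta_{\phi_c}(\gamma)\ge c\chi$ and $|\gamma|^2\le C(\chi^2+\chi'^2)\le C\chi$. So $\Delta(\phi_c+\lambda\gamma)\ge\Delta(\phi_c)+(c\lambda-C\lambda^2)\chi$.
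\end{proof}

Fix $\lambda_0>0$ small enough for Lemma \ref{onset} to hold for all $\lambda\le\lambda_0$, and for the first paragraph of the next proof.

\subsection{The resolution}

\begin{Prop}\label{res}
There is a closed definite 3-form on the interior of $P$ which has positive period on $S$ and which, outside a compact set, is isomorphic to $\phi_{\lambda_0}$ on the large end of $\cC$.
\end{Prop}

\begin{proof}
\emph{Coordinates on the cone.} For $\phi_{\lambda_0}$ we have $a=w(\lambda_0h-\beta/r^2)$ and $\mu=w(A\,\dd\log w-B\,\dd\theta)$, where
\[
A=p-2\beta/r^2-2\lambda_0h .
\]
The function $B(\theta)$ is positive by Lemma \ref{crit}, and $A/B$ is bounded. For small $\lambda_0$, $A$ has a single zero, which is close to $\theta_0$, and $A$ changes there from positive to negative. So each leaf of $\ker\mu$ is a graph over $w\in(0,\infty)$, and $\theta$ tends to this zero along it as $w\to\infty$. This gives global coordinates $(l,w)$ on $\Sigma$, and functions $a^c,b^c,F^c$ satisfying \eqref{ineq}. All three tend to $+\infty$ with $w$, locally uniformly in $l$. For $F^c$ this holds because $wF^c_w/F^c$ is a positive function of $\theta$ alone.

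\emph{A germ along $S\cup K$.} Take three copies $R_{\rm I},R_{\rm II},R_{\rm III}$ of $\R^7$. Glue $R_{\rm I}$ to $R_{\rm II}$ by $(x,y)\mapsto(x^{-1},yx)$, and $R_{\rm II}$ to $R_{\rm III}$ by $(x,y)\mapsto(|y|^2yx\bar y,\,y^{-1})$. These maps preserve $w=r^2s$ and act on $(q,n)$ by $\kappa$ and $\iota$, so the three copies are charts of types I, II and III. The first map turns the flux $f$ into $f^*$. The second preserves $x\cdot\omega$.

The set $\{y=0\}$ in $R_{\rm I}\cup R_{\rm II}$ is a 3-sphere $S$. The set $\{x=0\}$ in $R_{\rm II}\cup R_{\rm III}$ is a 4-sphere $K$ with normal bundle $\Lambda^2_+T^*K$. They meet once, transversally, so a regular neighbourhood of their union is $P$. Let $\Gamma$ be the union of $S$, $K$, $\{x=0\}\subset R_{\rm I}$ and $\{y=0\}\subset R_{\rm III}$. Near $\Gamma$ we take the form $\dd(x\cdot\omega+f\sigma)$, with the following fluxes. Here $\psi(s)$ is $0$ for small $s$ and $1$ for $s\geq1$.
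\begin{itemize}
\item Near $\{x=0\}\subset R_{\rm I}$, $f=c(r)s^3$. Here $c>0$, $c=1$ near $0$, and $c=\lambda_0r^2$ for $r\ge1$.
\item Near $S$, in $R_{\rm I}$, $f=f_0(s)+\psi(s)r^2s$. Here $f_0'>0$, $f_0=s^3$ for small $s$, and $f_0=1-s^{-3}$ for large $s$. Near the origin of $R_{\rm II}$ the flux is then $s^3-1$.
\item Near $K$, interpolate between the 2-forms $|x|^3\sigma$ of $R_{\rm II}$ and of $R_{\rm III}$, using a cut-off function of $r$.
\item Near $\{y=0\}\subset R_{\rm III}$, $f=f_1(s)+\psi(s)r^2s$. Here $f_1'>0$, $f_1=s^3$ for small $s$, and $f_1=1+\beta(0)s$ for $s\ge1$.
\end{itemize}
Along $\Gamma$ this form is $\phi_\del$ plus a positive multiple of $\dd x^{123}$ in the relevant chart. So it is definite near $\Gamma$. Its period on $S$ is $4\pi$, and $S$ has the orientation fixed in the introduction. Off $\Gamma$ it has the shape $\phi[\mu,a,b]$, with $b=f-1$ in $R_{\rm III}$. It agrees with $\phi_{\lambda_0}$, including the functions $a$ and $b$, far out along both ends of $\Gamma$.

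The image of $\Gamma$ in the orbit space is the boundary curve $\{w=0\}$. Exactly one leaf of $\ker\mu$ starts at each point of this curve. Indeed, along $\{x=0\}$ the form $\mu/w$ is smooth and restricts to $\pm2\,\dd\log r$. Along $\{y=0\}$ the form $\mu$ restricts to $\pm2f_s\dd s\ne0$. At each of the three origins, $\mu=\pm s\,\dd(r^2-3s^2)$.

Take a compact interval $J$ of these leaves, with both ends in the region where the germ agrees with the cone. Identify $J$ with the corresponding interval of leaves of the cone, by the identity near its ends. The germ is then given by functions $a^g,F^g$ on $J\times(0,w_0]$, for some $w_0>0$, which satisfy \eqref{ineq} and equal $a^c,F^c$ near $\del J$.

\emph{Interpolation.} Choose $w_1$ so large that $a^c(l,w_1)>a^g(l,w_0)$ and $b^c(l,w_1)>b^g(l,w_0)$ for all $l\in J$. Then there is a function $a$ with $0<a_w<1$ which equals $a^g$ for $w\le w_0$, and equals $a^c$ for $w\ge w_1$ and near $\del J$.

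Now fix $a$. Since $F^c\to\infty$, there is a function $F$ with $F_w>0$ and the following properties:
\begin{itemize}
\item $F=F^g$ for $w\le w_0/2$, and $F\ge F^g$ for $w\le w_0$;
\item $F$ is as large as we like for $w_0\le w\le w_1$;
\item $F\ge F^c$ for $w\ge w_1$, with equality for large $w$.
\end{itemize}
Such an $F$ satisfies \eqref{ineq}. Near $\del J$ so does $F^c$. For fixed $a$, the conditions \eqref{ineq} are convex in $F$ and involve no $l$-derivative of $F$. So a partition of unity in $l$ makes $F=F^c$ near $\del J$.

By Lemma \ref{crit}, the form $\phi[F\dd l,a,w-a]$ is definite. It extends across $w=0$ by the germ, and it equals $\phi_{\lambda_0}$ outside a compact set. In the orbit space, the region between a thin neighbourhood of $S\cup K$ and a large level of $t$ is a rectangle. So the resulting manifold is the interior of $P$.
\end{proof}

In particular $N\cong\del P$. By dilating, the tip of $(\cC,\phi_{\lambda_0})$ can be resolved with any period $v>0$, changing the form only on $\{t\le Cv\}$.

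\section{Cobordisms with defects}\label{def}

\begin{Defn}
An \emph{$\ep$-defect} of a closed 3-form $\phi$ is a chart $B\times\{|y|<R/\ep\}\subset\IH\times\HH$, with $B$ a rectangular box and $R>0$, in which
\[
\phi=\phi_0-g\,\dd x^{123}+E .
\]
Here $g\ge0$ has compact support in $B\times\{|y|<R\}$, $|E|\le\ep$, and $E$ vanishes on each slice $\{x\}\times\HH$.
\end{Defn}

\begin{Prop}\label{defects}
Let $\rho_t$, $t\in[0,1]$, be a smooth path of exact $\SLC$ 3-forms on a closed 6-manifold $N$, and let $\ep>0$. There is a closed 3-form on $N\times[0,1]$ with boundary values $\rho_0,\rho_1$, which is definite outside the supports of the functions $g$ of finitely many disjoint $\ep$-defects. Its formal class is that of $\dd t\w\omega_t+\rho_t$, for any taming forms $\omega_t$.
\end{Prop}

\begin{proof}
We may take $\ep$ as small as we like. We first join a closed form $\rho$ to $\rho+h\,\dd\beta$, where $\beta$ is a given 2-form and $h$ is small. The constants $C$ depend only on $\rho$ and $\beta$.

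Choose finitely many $(1,0)$-forms $\zeta_j$ spanning at each point, and put $\xi_j=i\zeta_j\w\bar\zeta_j$. After scaling the $\zeta_j$ up, $\omega=\beta+\sum\xi_j$ is a taming form. Take a partition of unity $\chi_a$ of bounded overlap, subordinate to balls of radius $Rh$ about points $p_a$, with $|\dd\chi_a|\le C/(Rh)$. Colour the points $p_a$ so that two of the same colour are at least $Rh/\ep^2$ apart. The number of colours is bounded independently of $h$.

To the pairs $(j,\text{colour})$, in lexicographic order, assign disjoint closed subintervals of $(0,1)$. Let $\psi_{j,a}$ rise monotonically from $0$ to $1$ inside the interval assigned to $j$ and the colour of $p_a$. On $N\times[0,h]$ put
\[
\phi=\rho+\dd\Big(t\omega-h\sum_{j,a}\psi_{j,a}(t/h)\,\chi_a\,\xi_j\Big).
\]
The boundary values are $\rho$ and $\rho+h\,\dd\beta$.

At any given time there is at most one $j$ for which $\sum_a\psi_{j,a}\chi_a$ is non-constant. Dilate by $1/h$ about a point $p$. On bounded regions, $\phi$ then differs by $O(h)$ from the closed form
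\begin{equation}\label{model}
\big(\dd t\w\omega(p)+\rho(p)\big)-\sum_a\psi_{j,a}'\chi_a\,\dd t\w\xi_j(p)-\sum_a\psi_{j,a}\,\dd\chi_a\w\xi_j(p).
\end{equation}
The last sum has norm at most $C/R$. So for large $R$, $\phi$ is definite outside the supports of the functions $\psi'_{j,a}\chi_a$.

Now take $p=p_a$. A complex hyperplane in $\ker\zeta_j(p)\subset T_pN$ is a coassociative plane for the first term of \eqref{model}. Choose linear coordinates $(x,y)$ in which this term is $\phi_0$, this plane is $\HH$, and $x^1$ is proportional to $t$. Then $\xi_j(p)$ involves only the $\dd x^i$, and $\dd t\w\xi_j(p)$ is a non-negative multiple of $\dd x^{123}$. So, for large $R$, \eqref{model} has an $\ep$-defect of size at most $CR/\ep$, whose $x^1$-side is the time interval assigned to $(j,a)$. The colouring makes these boxes disjoint.

Near each box, the difference between $\phi$ and \eqref{model} is closed and $O(h)$, so it has a primitive of size $O(h)$. Subtract the derivative of a cut-off of this primitive. For small $h$, this makes $\phi$ equal to \eqref{model} on the box and keeps it definite elsewhere.

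Finally write $\rho_t=\dd\beta_t$, and apply the above to $\rho=\rho_t$ and $\beta=(\beta_{t+h}-\beta_t)/h$. These data range over a compact family, so one small $h$ works for all $t$. Join the resulting pieces by (G). After adding the terms $g\,\dd x^{123}$, the form on each piece is uniformly close to $\dd t\w\omega+\rho$. This identifies the formal class.
\end{proof}

\section{Threading a defect}\label{thr}

Let $Y$ be the union of $\cC\cap\{t\le3\}$ and a collar $N\times[0,1]$. Suppose that $Y$ carries a closed form $\phi$ which equals $\phi_c+\lambda_0\dd(\chi\Theta)$ on the cone, as in Lemma \ref{onset}, and is as in Proposition \ref{defects} on the collar. Near the edge,
\begin{equation}\label{edge}
\phi=\dd\big(x\cdot\omega+\tfrac13c(y)|x|^3\sigma\big),\qquad c=3\lambda_0\chi(|y|^2)|y|^2 .
\end{equation}
Fix a function $k$, equal to $1/4\pi$ on $[1/16,\infty)$, such that $k(|u|)\sigma$ is a smooth 2-form on $\IH$.

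\begin{Prop}\label{thread}
Suppose $\ep$ is less than a universal constant. For all small $\delta>0$ we can change $\phi$ in the interior of $\{t>2\}\cup(N\times[0,1])$, keeping it closed and keeping its formal class, so that outside $\{t\le1\}$ it is definite except on disjoint \emph{threads}, one for each defect. A thread is an embedded copy of $\{u\in\IH:|u|\le\delta/8\}\times X$ on which
\begin{equation}\label{thform}
\phi=\dd\Big(u\cdot\omega+\big(\tfrac13c(y)|u|^3-m(y)\,k(|u|/\delta)\big)\sigma\Big).
\end{equation}
Here $X\subset\HH$ is a solid of revolution about the real axis, made of three consecutive pieces.
\begin{enumerate}
\item[(a)] A cylinder of radius $10R$ and length comparable to $\delta^{-3}$, on which $c=1$. The function $m$ satisfies $|m|+|\dd m|=O(\delta^3)$. It is supported within distance $2R$ of the axis of this cylinder, and at least a fixed fraction of its length away from both ends.
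\item[(b)] A piece independent of $\delta$, on which $c>0$.
\item[(c)] The part of the edge where $t\le2$ and $q$ lies in a small ball $U\subset S^3$ independent of $\delta$. Here \eqref{thform} is \eqref{edge}, after a fixed affine change of coordinates. Different threads have disjoint balls $U$.
\end{enumerate}
\end{Prop}

\begin{proof}
Consider one defect. In this proof $C$ is a universal constant, while the constants in $O(\delta)$ may depend on all data fixed before $\delta$. Choose a closed box $B_0\subset B$ whose interior contains the projection of $\operatorname{supp}g$, and let $x_*$ be a corner of $B_0$.

Put $L=R/(4\ep)$. For $s\in\R$ and $y'\in\IH$, let
\[
T(s,y')=e^{is/L}(y'-iL)+iL,\qquad\text{so that}\qquad\dd T=e^{is/L}\big((1+iy'/L)\,\dd s+\dd y'\big).
\]
This embeds a solid torus $(\R/2\pi L\mathbb Z)\times\{|y'|\le10R\}$ in the chart. The ball $\{|y|\le R\}$ lies in the image of $\{|s|<2R,\ |y'|<2R\}$. Left multiplication preserves the $\omega_i$, so $T^*\omega_i$ is within $C\ep$ of the constant form $\omega_i$ in the coordinate $s+y'$.

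\emph{The band.} Choose an embedded arc which starts at $(x_*,T(5R,0))$, tangent to the $s$-direction. It should leave the solid torus inside the slice $\{x=x_*\}$ before $s$ reaches $10R$. After that it should avoid the product of $B_0$ with the solid torus, the other defects and the other arcs. It ends by running radially inward along the edge, from $t=5/2$.

The group $\G$ is connected, and it is transitive on pairs consisting of a coassociative plane and a unit vector in it. So there are coordinates $(u,s,y')$ about the arc, with the arc as $s$-axis, such that along the arc $\phi$ is within $C\ep$ of $\phi_0$ and vanishes on the tangent spaces of the strip $\{u=0\}$. We take them to extend $(x-x_*,s,y')$ at the start. At the end we take them to extend the coordinates of \eqref{edge}, after a change $(x,y)\mapsto(\kappa^2x,y/\kappa)$ which makes $c=1$ there and a Euclidean motion preserving the $\omega_i$. We also keep the strip inside $\{x=x_*\}$ until it has left the solid torus.

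The restriction of $\phi$ to the strip is closed and vanishes along the axis. Contracting in $y'$ gives it a primitive of size $O(|y'|^2)$, which is zero on the initial and final portions of the strip. Subtract the derivative of a cut-off of this primitive. After this arbitrarily small change, $\phi$ vanishes on a thin strip. This strip gives the piece (b). All of this is done before $\delta$ is chosen.

\emph{Concentration.} Order the points of $(x_*+\delta\mathbb Z^3)\cap B_0$ as $x_1,\dots,x_n=x_*$. We go through them layer by layer, with consecutive points adjacent in the lattice. Let $\pi_j(x)$ be the translates of a partition of unity at scale $\delta$, centred at the $x_j$, and put $m_j(y)=\int g\pi_j\,\dd x$. Then $|m_j|+|\dd m_j|=O(\delta^3)$, and $m_j=0$ for a fixed fraction of the indices at each end.

Let $b_j$ be the 3-form $\dd(k(|u|/\delta)\sigma)$ in the variable $u=x-x_j$. It has integral $1$. By the Poincar\'e lemma with compact supports, there are 2-forms $\theta_j$ in the variables $x$, depending on $y$ and supported within $O(\delta)$ of $x_j$, with
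\[
\dd_x\theta_j=g\pi_j\,\dd x^{123}-m_jb_j,\qquad|\theta_j|+|\dd_y\theta_j|=O(\delta).
\]
Add $\sum\dd\theta_j$ to $\phi$. It becomes $\phi_0+E-\sum m_jb_j+O(\delta)$.

\emph{The helix.} Define a path $x(s)$ by $x(s)=x_j$ for $|s-2\pi Lj|\le10R$. In between, let it move along the segment from $x_j$ to $x_{j+1}$, with the same parametrisation for each $j$ and with speed at most $C\delta/L$. Two values of $s$ which differ by a non-zero multiple of $2\pi L$ give points at distance at least $\delta/\sqrt2$. So
\[
(u,s,y')\mapsto\big(x(s)+u,\ T(s,y')\big),\qquad|u|<\delta/4,\quad 2\pi L\le s\le2\pi Ln+5R,
\]
is an embedding. It gives the piece (a), and it continues into the band. Let $m=m_j\circ T$ for $|s-2\pi Lj|\le2R$, and $m=0$ elsewhere. Let $c=1$ until close to the end of the band, where we interpolate to the function $c$ of \eqref{edge}.

Let $\alpha$ be the difference between $\phi$ and the right-hand side of \eqref{thform}, on $\{|u|<\delta/4\}\times X$. It is closed, $|\alpha|\le C\ep+O(\delta)$, and it vanishes near the piece (c). Every term of $\phi$ in the defect contains a factor $\dd x^i$. So the restriction of $\alpha$ to $\{u=0\}$ has size at most $C\delta/L$ where $x'(s)\ne0$, and it is zero elsewhere. Contracting first in $u$ and then in $y'$, we find a primitive of $\alpha$ of size at most $C\ep\delta+C\delta R/L\le C\ep\delta$.

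Cut this primitive off in $\delta/8\le|u|\le\delta/4$ and just outside $X$, and subtract its derivative from $\phi$. The change has size at most $C\ep+O(\delta)$, and \eqref{thform} now holds. Outside the thread, the form on the regions we have changed is within $C\ep+O(\delta)$ of $\phi_0$, so it is definite. Apart from multiples of $\dd x^{123}$, all the changes were small, so the formal class is unchanged.
\end{proof}

\section{Absorption, and the proof of Theorem \ref{fill}}\label{abs}

\subsection{Absorbing a thread}

\begin{Prop}\label{absorb}
For small $\delta$, the form of Proposition \ref{thread} can be replaced by a closed, admissible form on $Y$ which agrees with it near $\del Y$ and near the tip, and has the same formal class. Near its degenerate set, $Y$ is foliated by fibres of towers, and $H$ is tangent to these fibres at degenerate points. Every degenerate point is joined to a definite point by a path in its fibre.
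\end{Prop}

\begin{proof}
The threads lie over disjoint sets of fibres, so we treat one of them. The constants below do not depend on $\delta$. On the thread put $\tau=8|u|/\delta\in[0,1]$, so that it is a flat tower with metrics $(\delta\tau/8)|\dd y|^2$.

We shall cut the thread and the cone along a low level, and reglue by a diffeomorphism $\Psi$ of the base which carries the support of $m$ to open fibres. Such a regluing is possible whenever $\Psi$ pulls the low level back to a metric smaller than a high level.

\emph{Step 1: fixed data in the cone.} Let $D^3=\{|z|\le1\}$ parametrise $U$. Parametrise a compact family of fibres of the cone by $(\vs,z)\in[0,2]\times D^3$, with $\vs$ a function of $l$. We choose it so that the fibres with $\vs\geq1$ close up on the edge and those with $\vs$ near $0$ are open. Put $g_0=\dd\vs^2+|\dd z|^2$.

Choose a small ball $V$ of open fibres in $(0,1)\times\{|z|<0.6\}$, and numbers $s_0<s_1<s_2$. We require that over $V$, in the type IV chart, the range $s_0\le s\le s_1$ lies in $\{\theta>8\}$ and the level $s=s_2$ lies in $\{7<\theta<8\}$. Choose a level $g^-$ over $[0,2]\times D^3$ which lies in $\{\theta<8\}$ and equals $s=s_2$ over $V$.

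Let $\Psi_1$ be a diffeomorphism of $\R\times D^3$ which maps $[3,4]\times\{|z|\le1/2\}$ into $V$ by a similarity from $g_0$ to the flat metric of the type IV chart. By the disc theorem, we can take it to be the end of an isotopy $\Psi_{1,t}$ from the identity supported in $(0,5)\times\{|z|<0.6\}$.

Now dilate all of these data by $c_1\delta$, where $c_1>0$ is a small constant chosen in Step 2. For some $C_1$ independent of $c_1$, we have $\Psi_{1,t}^*g^-\le C_1c_1\delta\,g_0$ on $\Psi_{1,t}^{-1}\{\vs\le2\}$, for all $t$.

\emph{Step 2: the upper level.} The metrics of the tower of the cone tend to infinity. So there is $C_2$, independent of $c_1$, such that the level $w=C_2c_1\delta$ exceeds $2C_1c_1\delta\,g_0$ over $[0,2]\times D^3$. Define $g^+$ to be this level, continued over the piece (c) until it meets the level $\tau=1/2$. From there on let $g^+$ be $\tau=1/2$, smoothing the corner. For small $c_1$ the two levels meet in $\{t<1\}$.

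Let $\hat X$ be the union of $[0,2]\times D^3$ with the part of $X$ beyond it. Extend $(\vs,z)$ to coordinates $\hat X=[0,\ell]\times D^3$ as follows.
\begin{itemize}
\item On (c), $z$ parametrises $U$ and $\vs$ is a function of $|y|$.
\item On (b), use fixed coordinates, up to a translation of $\vs$.
\item On (a), which is $[\ell_1,\ell]\times D^3$ with $\ell_1\geq4$, the flat metric is $(10R)^2g_0$.
\end{itemize}
On (c), the metric $g^+$ has no cross terms, and its $z$-part is a multiple of $w\ge C_2c_1\delta$. So, if $\vs$ varies slowly enough there and $c_1$ is small, then
\begin{equation}\label{upper}
g^+>C_1c_1\delta\,g_0\quad\text{on all of }\hat X .
\end{equation}

\emph{Step 3: the diffeomorphism.} Choose a diffeomorphism $\varphi$ of $[0,\ell]$ with the following properties:
\begin{itemize}
\item it is the identity on $[0,2]$ and on $[\ell-1,\ell]$;
\item it maps $[\ell_1,\ell-3]$ affinely onto $[3,4]$, with slope $1/\ell_2$, say;
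\item $\varphi'\le1$ on $\varphi^{-1}[0,5]$.
\end{itemize}
Let $\kappa(z)\in[0,1]$ equal $1$ for $|z|\le0.6$ and $0$ for $|z|\geq0.7$. Put
\[
\Psi_2(\vs,z)=\big(\vs+\kappa(z)(\varphi(\vs)-\vs),\,z\big),\qquad\Psi=\Psi_1\circ\Psi_2 .
\]
Let $\Psi_t$ be the isotopy which runs linearly from the identity to $\Psi_2$, and then along $\Psi_{1,t}\circ\Psi_2$ to $\Psi$.

The map $\Psi_2$ is 1-Lipschitz for $g_0$ on the preimage of $\{\vs\le2\}\cup([0,5]\times\{|z|\le0.6\})$. So by \eqref{upper}, $\Psi_t^*g^-<g^+$ on $\Psi_t^{-1}\{\vs\le2\}$. The fibres with $\vs\geq1$ are discs, and contain arbitrarily small levels. We can therefore lower $g^-$ over $\vs>1$, and extend it over $\hat X$, so that
\begin{equation}\label{short}
\Psi_t^*g^-<g^+\quad\text{on all of }\hat X,\text{ for all }t .
\end{equation}

\emph{Step 4: the new tower.} Ignore the flux for the moment. Remove the part of the tower between $g^-$ and $g^+$, and insert a tower from $\Psi^*g^-$ to $g^+$. Its lower end is attached to the part below $g^-$ by the map which $\Psi$ induces on $\Lambda^2T^*\hat X$. This map preserves $\vartheta$. By \eqref{short} and \S\ref{tow}, we can choose the new tower to join both ends smoothly, and to equal the old one for $|z|\geq0.8$, for $\vs\ge\ell-1/2$, and near $\vs=0$.

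Let $X_0=[\ell_1,\ell-3]\times\{|z|\le1/2\}$. Over $X_0$ we prescribe the new tower explicitly. Since $\Psi(X_0)\subset V$, the old tower over $\Psi(X_0)$ pulls back to $(\delta\tau/8)(10R)^2(\ell_2^{-2}\dd\vs^2+|\dd z|^2)$, after a linear change from $s$ to $\tau$. The levels $s_0,s_1,s_2$ become levels $\tau_0,\tau_1,\tau_2$. These do not depend on $\delta$, and they are below $1/8$ if $c_1$ is small. We take
\begin{equation}\label{squash}
g_\tau=\frac{\delta\tau}{8}(10R)^2\big(\ell_2^{-2\psi(\tau)}\dd\vs^2+|\dd z|^2\big),\qquad\tau_0\le\tau\le1,
\end{equation}
where $\psi$ is non-increasing, equal to $1$ for $\tau\le1/8$, and equal to $0$ for $\tau\geq1/4$. So over $X_0$ there is a single flat tower, running from the definite part of the cone to the boundary of the thread. As $\ell_2=O(\delta^{-3})$, it has $\Lambda=O(|\log\delta|)$.

\emph{Step 5: the new flux.} By Proposition \ref{thread}(a), there is a fixed cut-off function $\chi_*$, supported in the interior of $[3,4]\times\{|z|\le1/2\}$, such that $\chi_0=\chi_*\circ\Psi_2$ equals $1$ on the support of $m$. Choose three further cut-offs, with derivatives bounded independently of $\delta$ wherever $c>0$.
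\begin{itemize}
\item $\chi_1$ on $\hat X$, equal to $1$ on $\{|z|\le0.8,\ \vs\le\ell-1/2\}$ and to $0$ near $\{|z|=1\}\cup\{\vs=\ell\}$.
\item $\psi_1(\tau)$, non-decreasing, equal to $0$ for $\tau\le1/2$ and to $1$ near $\tau=1$.
\item $\psi_0(\tau)$, equal to $0$ near $\tau_0$ and to $1$ for $\tau\geq\tau_1$.
\end{itemize}
Choose a constant $C_3>0$ with $|m|\le C_3\delta^3$. Replace the flux in \eqref{thform} by
\begin{equation}\label{flux}
f=\frac13\Big(\frac{\delta\tau}8\Big)^3c\,(1-\chi_1+\chi_1\psi_1)-\psi_1\frac m{4\pi}-(1-\psi_1)\,\psi_0\,C_3\delta^3(2-\tau)\chi_0^2 .
\end{equation}
The last term lives on the tower \eqref{squash}, so it continues across the gluing into the cone. There it is added to the flux $a$ of the type IV chart. The other two terms vanish wherever the tower has been changed. The new form is smooth and closed, and it agrees with the old one near the boundary of the region considered.

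We check that it is admissible, using Lemma \ref{tower}. Outside $X_0$, the flux is $f=\delta^3\tilde c\,\tau^3$, where $\tilde c\ge0$ is non-decreasing in $\tau$ and has bounded second derivatives. So $|\dd_y\tilde c|^2\le C\tilde c$. Where $\tilde c>0$, the tower is flat with $\Lambda=1/\tau$, and
\[
f_\tau\ge3\delta^3\tilde c\,\tau^2,\qquad\Lambda|\dd_yf|^2_g\le C\delta^5\tilde c\,\tau^4 .
\]
So the form is definite there, including at $u=0$. Where $\tilde c=0$ we have $\dd f=0$, and the form is $\dd\vartheta$.

On the tower \eqref{squash}, first let $\tau\geq\tau_1$. Here $c=\chi_1=1$. Put $G=\psi_1+(1-\psi_1)\chi_0^2$. The terms of $f_\tau$ containing $\psi_1'$ have non-negative sum, by the choice of $C_3$. Also $|\dd\chi_0|^2_{g_\tau}\le C/\delta$, because $g_\tau$ is at least a constant times $\delta\,\Psi_2^*g_0$. Hence
\[
f_\tau\ge C^{-1}\delta^3G,\qquad\Lambda|\dd_yf|^2_g\le C\delta^5|\log\delta|\,G .
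\]
By \eqref{margin}, $a_\tau\ge\frac12\Lambda|\dd_ya|_g^2$, strictly in the definite part of the cone. Since $|\dd_y(a+f)|^2\le2|\dd_ya|^2+2|\dd_yf|^2$, the total flux $a+f$ satisfies Lemma \ref{tower}(2) wherever $G>0$, once $\delta$ is small. Where $G=0$ we have $\dd f=0$, and the form is $\dd(\vartheta+a\sigma)$, which is admissible.

Finally let $\tau_0\le\tau\le\tau_1$. After dividing by $\delta$ and using the coordinates given by $\Psi_2$, the form is an $O(\delta^2)$ perturbation of a fixed definite form. So it is definite.

\emph{Step 6: fibres and the formal class.} Start at a degenerate point and move up its fibre. If the path enters a new tower, it leaves through $g^+$ and does not return. It then reaches either the definite part of a thread or the region $t>1$ of the cone. This proves the assertion about paths.

The terms involving $m$ and $C_3$ live on flat towers, where a large multiple of $\dd\tau\w\sigma$ makes the form definite. So they can be scaled to zero without changing the formal class, and the forms which remain are admissible. By \eqref{short} and convexity, Step 4 can be carried out continuously along the isotopy $\Psi_t$. This identifies the reglued manifold with $Y$, and deforms the new tower to the old one through towers. Scaling $\chi_1$ to zero then gives a path of admissible forms ending at \eqref{thform} with $m=0$. That form has the original formal class.
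\end{proof}

\subsection{Removing the degenerate set}

\begin{Prop}\label{final}
The form $\phi$ of Proposition \ref{absorb} can be perturbed to a closed definite form on $Y$, with the same boundary value and formal class, which equals $\phi_\lambda$ near the tip for some $\lambda\in(0,\lambda_0]$.
\end{Prop}

\begin{proof}
Let $D$ be the degenerate set, and choose $t_*>0$ so that $\phi=\phi_c$ on $\{t\le2t_*\}$. For a point of $D$, take a path in its fibre up to the first definite points. Choose a foliated chart $(u^1,u^2,u^3;y)$ about this path, with $(u^1,u^2,u^3)$ oriented coordinates on the fibres and the path along the $u^1$-axis.

Consider $\gamma=\dd\big(\psi(u^1)\,\chi(u^2,u^3,y)\,\dd u^{23}\big)$. Here $\chi\geq0$ is a bump function with small support. The function $\psi$ has compact support, has $\psi'>0$ at the given point, and decreases only where $\phi$ is definite. Then $\gamma|_H\ge0$ on $D$, with strict inequality at the given point. A finite sum of such forms gives a compactly supported exact form $\gamma_*$ with $\gamma_*|_H\geq0$ on $D$, strictly on $D\setminus\{t<t_*\}$.

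Let $\chi_*(t)$ equal $1$ for $t\le t_*$ and $0$ for $t\geq2t_*$. For large $C$, the form $\gamma=\dd(\chi_*\Theta)+C\gamma_*$ is positive on $H$ along all of $D$. It equals $\dd\Theta$ near the tip. By Corollary \ref{pert} and Lemma \ref{onset}, $\phi+\lambda\gamma$ is definite for small $\lambda>0$.
\end{proof}

\subsection{Proof of Theorem \ref{fill}}

Replacing $\Phi$ by $-\Phi$ reverses the orientations of both $P$ and $S$, and does not affect the statement. So we may assume that $\Phi$ induces the same orientation as the form of Proposition \ref{res}.

Write $P=P_0\cup(N\times[0,1])$, where $P_0$ is $\cC\cap\{t\le3\}$ with its tip resolved inside $\{t<1\}$. The space $P_0$ is homotopy equivalent to $S^3\vee S^4$, and $\pi_k(\R P^7)=0$ for $2\le k\le6$. So, after a homotopy fixed near $\del P$, the form $\Phi$ equals the resolution of $\phi_{\lambda_0}$ on $P_0$.

On the collar, $\Phi$ restricts to a path of $\SLC$ 3-forms. Its endpoints are closed, hence exact, since $H^3(N)=0$. By (H2) and the convexity of the taming condition, we may assume that this is a smooth path of exact forms.

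Apply Proposition \ref{defects} to this path, with $\ep$ as in Proposition \ref{thread}. Using (G), attach the result to the form $\phi_c+\lambda_0\dd(\chi\Theta)$ on $\cC\cap\{t\le3\}$. Propositions \ref{thread}, \ref{absorb} and \ref{final} now give a closed definite form on $Y$ which has boundary value $\rho$ and equals $\phi_\lambda$ near the tip.

Still closer to the tip, replace $\phi_\lambda$ by $\phi_c+\dd(\lambda(t)\Theta)$, where $\lambda(t)$ rises from $\lambda$ to $\lambda_0$ as $t$ decreases. If $|t\lambda'(t)|$ is small enough, this form is definite, by Lemma \ref{onset} and compactness of $[\lambda,\lambda_0]$. The form now equals $\phi_{\lambda_0}$ near the tip, and its formal class is that of $\phi_{\lambda_0}$ on the cone and $\Phi$ on the collar.

For every sufficiently small $v>0$, resolve the tip with period $v$ by Proposition \ref{res}. The result is a closed $\G$ 3-form on $P$ with boundary value $\rho$ and period $v$ on $S$. It is homotopic to $\Phi$ through $\G$ 3-forms restricting to $\rho$.\qed

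\begin{thebibliography}{99}
\bibitem{Ba} Baraglia, D., `Moduli of coassociative submanifolds and semi-flat $\G$-manifolds', \emph{J. Geom. Phys.} \textbf{60} (2010), 1903--1918.

\bibitem{BEM} Borman, M.S., Eliashberg, Y. and Murphy, E., `Existence and classification of overtwisted contact structures in all dimensions', \emph{Acta Math.} \textbf{215} (2015), 281--361.

\bibitem{Br} Bryant, R.L., `Some remarks on $\G$-structures', in \emph{Proceedings of G\"okova Geometry-Topology Conference 2005} (2006), 75--109.

\bibitem{BS} Bryant, R.L. and Salamon, S.M., `On the construction of some complete metrics with exceptional holonomy', \emph{Duke Math. J.} \textbf{58} (1989), 829--850.

\bibitem{CHNP} Corti, A., Haskins, M., Nordstr\"om, J. and Pacini, T., `$\G$-manifolds and associative submanifolds via semi-Fano 3-folds', \emph{Duke Math. J.} \textbf{164} (2015), 1971--2092.

\bibitem{CN1} Crowley, D. and Nordstr\"om, J., `New invariants of $\G$-structures', \emph{Geom. Topol.} \textbf{19} (2015), 2949--2992.

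\bibitem{CN2} Crowley, D. and Nordstr\"om, J., `The classification of 2-connected 7-manifolds', \emph{Proc. London Math. Soc.} \textbf{119} (2019), 1--54.

\bibitem{D1} Donaldson, S.K., `Remarks on $\G$-manifolds with boundary', \emph{Surveys in Differential Geometry} \textbf{22} (2018), 103--124; arXiv:1802.09694.

\bibitem{D2} Donaldson, S.K., `Adiabatic limits of co-associative Kovalev--Lefschetz fibrations', in \emph{Algebra, Geometry, and Physics in the 21st Century}, Progress in Mathematics \textbf{324} (2017), 1--29.

\bibitem{EMi} Eliashberg, Y. and Mishachev, N., \emph{Introduction to the $h$-Principle}, Graduate Studies in Mathematics \textbf{48} (American Mathematical Society, 2002).

\bibitem{EMu} Eliashberg, Y. and Murphy, E., `Making cobordisms symplectic', \emph{J. Amer. Math. Soc.} \textbf{36} (2023), 1--29.

\bibitem{Fe} Fern\'andez, M., `An example of a compact calibrated manifold associated with the exceptional Lie group $\G$', \emph{J. Differential Geom.} \textbf{26} (1987), 367--370.

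\bibitem{FFKM} Fern\'andez, M., Fino, A., Kovalev, A. and Mu\~noz, V., `A compact $\G$-calibrated manifold with first Betti number $b_1=1$', \emph{Adv. Math.} \textbf{381} (2021), 107623.

\bibitem{FF} Fino, A. and Fowdar, U., `Strong $\G$-structures with torsion: a survey and new examples', arXiv:2611.04460 (2026).

\bibitem{Hi} Hitchin, N.J., `The geometry of three-forms in six and seven dimensions', arXiv:math/0010054 (2000).

\bibitem{J} Joyce, D.D., \emph{Compact Manifolds with Special Holonomy} (Oxford University Press, 2000).

\bibitem{MM} Mart\'in-Merch\'an, L., `Closed $\G$ structures on compact manifolds satisfying the known topological obstructions to holonomy $\G$ metrics', arXiv:2508.12658 (2025).

\bibitem{Ma} Mayther, L.H., `Relative $h$-principles for closed stable forms', arXiv:2309.08721 (2023).

\bibitem{Ma2} Mayther, L.H., `Unboundedness above of the Hitchin functional on $\G$ 3-forms and associated collapsing results', preprint (2023).

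\bibitem{Wi} Wilkens, D.L., `Closed $(s-1)$-connected $(2s+1)$-manifolds, $s=3,7$', \emph{Bull. London Math. Soc.} \textbf{4} (1972), 27--31.
\end{thebibliography}

\end{document}
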